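\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\er}{\mathbf e_r}
\newcommand{\et}{\mathbf e_\theta}
\newcommand{\dd}{\mathfrak d}
\newcommand{\rr}{\mathsf r}
\newcommand{\ee}{\mathsf e}
\newcommand{\he}{\hat\eta}
\allowdisplaybreaks

\title{\bf Finite Time Blow-up of the Velocity in Incompressible Nematic Liquid Crystal Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Cauchy problem for the simplified Ericksen--Leslie system in three dimensions, with arbitrary positive material constants and no external force. We prove that the fluid velocity can become infinite in finite time, even if the fluid starts from rest and the director is smooth, constant outside a ball and of arbitrarily small energy. Both $\|u\|_{L^\infty}$ and $\|\nabla u\|_{L^2}^2$ grow at least like $(|\log(T-t)|/(T-t))^{1/2}$, which exceeds the self-similar rate. Within a class of axisymmetric flows without swirl, the singularity is stable, and the data producing it are dense in the energy norm. It is created by a thin elastic ring which drags the fluid and shrinks to a point according to an explicit law.
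\end{abstract}

\section{Introduction}

The motion of an incompressible nematic liquid crystal of constant density is modeled by
\begin{align}
&u_t+(u\cdot\nabla)u-\nu\Delta u+\nabla p=-\lambda\dv(\nabla d\odot\nabla d),\qquad \dv u=0,\label{1.1}\\
&d_t+(u\cdot\nabla)d=\gamma(\Delta d+|\nabla d|^2d)\label{1.2}
\end{align}
in $\R^3\times(0,T)$. The unknowns are the velocity $u$, the pressure $p$ and the director $d$, which takes values in the unit sphere $\mathbb S^2$. The constants $\nu,\lambda,\gamma$ are positive, and $(\nabla d\odot\nabla d)_{ij}=\partial_id\cdot\partial_jd$. This simplification of the theory of Ericksen \cite{E} and Leslie \cite{Le} is due to Lin \cite{Lin}. With $\tau=\Delta d+|\nabla d|^2d$, smooth solutions satisfy
\begin{equation}\label{energy}
\frac12\frac d{dt}\int(|u|^2+\lambda|\nabla d|^2)\,dx+\int(\nu|\nabla u|^2+\lambda\gamma|\tau|^2)\,dx=0 .
\end{equation}

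The Ginzburg--Landau approximation of the system was analyzed by Lin and Liu \cite{LL}. Global weak solutions were obtained by Lin, Lin and Wang \cite{LLW} in two dimensions, and by Lin and Wang \cite{LW} in three dimensions for directors in a hemisphere. As for strong solutions in three dimensions, Li \cite{Li} proved, in bounded domains and for variable density with vacuum, that they are global if the product of the energy and $\|\nabla u_0\|_2^2+\|\nabla^2d_0\|_2^2$ is small.

Some smallness is needed, because the heat flow of harmonic maps can blow up \cite{CDY}. The known singularities of the coupled system are, however, singularities of the director. Huang, Lin, Liu and Wang \cite{HLLW} gave two examples in three dimensions. In the first the velocity is smooth and stationary. The second is topological, and does not tell whether the velocity is singular. In two dimensions, Lai, Lin, Wang, Wei and Zhou \cite{LLWWZ} constructed bubbling solutions for small $\lambda$. They proved an upper bound for the velocity and conjectured that it grows like $|\log(T-t)|$. For the Navier--Stokes equations, blow-up has recently been obtained with a specially designed smooth force \cite{OAI,LR}. To our knowledge, it has remained open whether the velocity in \eqref{1.1}--\eqref{1.2} can become unbounded from smooth data of finite energy. In this paper we show that it can.

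Let $(r,\theta,z)$ be cylindrical coordinates with frame $\er,\et,\mathbf e_z$, and let $e_1,e_2,e_3$ be the standard basis of the target space. We call $(u,d)$ \emph{symmetric} if
$$
u=u^r(r,z)\er+u^z(r,z)\mathbf e_z,\qquad d=d(r,z),
$$
where $u^r,d_1,d_3$ are even in $z$ and $u^z,d_2$ are odd in $z$. Let $\mathcal X$ be the set of symmetric pairs with $u\in H^3$, $\dv u=0$, $d-e_3\in H^4$ and $|d|=1$, with the $H^3\times H^4$ metric. We write $\|\cdot\|_q$ for the $L^q$ norm and set
$$
Q(y)=\frac{(2y_1,\,2y_2,\,|y|^2-1)}{1+|y|^2},\qquad y\in\R^2 .
$$

\begin{theorem}\label{main}
Let $\nu,\lambda,\gamma>0$, $(\bar u,\bar d)\in\mathcal X$ and $\varepsilon>0$. There is a map $d^\circ$, smooth if $\bar d$ is smooth, with
$$
(\bar u,d^\circ)\in\mathcal X,\qquad d^\circ=\bar d\ \text{ for }|x|\ge\varepsilon,\qquad \|d^\circ-\bar d\|_{H^1}<\varepsilon,
$$
such that for all initial data in a neighborhood of $(\bar u,d^\circ)$ in $\mathcal X$, the strong solution of \eqref{1.1}--\eqref{1.2} has maximal existence time $T<\varepsilon$ and the following properties, for some $c>0$.

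(i) For all $t$ close to $T$,
$$
\|u(t)\|_\infty\ge c\sqrt{\frac{|\log(T-t)|}{T-t}},\qquad
\|\nabla u(t)\|_2^2\ge c\sqrt{\frac{|\log(T-t)|}{T-t}} .
$$

(ii) For each $b>0$, both $u$ and $\nabla d$ are bounded on $\{|x|\ge b\}\times[0,T)$.

(iii) There are an orthogonal matrix $\mathsf O$ and positive functions $R(t),\mu(t)$ such that $|\mathsf Od-Q((r-R,z)/\mu)|\le\frac1{10}$ for $|x|\le2R(0)$ and, as $t\to T$,
$$
R^2=\Big(\frac\lambda\nu+o(1)\Big)(T-t)|\log(T-t)|,\qquad c\le\frac{\mu\,|\log(T-t)|^2}{T-t}\le\frac1c .
$$
\end{theorem}

\begin{remark}\rm
For $(\bar u,\bar d)=(0,e_3)$ the fluid starts from rest, and the energy is as small as we wish. By (i), $\sqrt{T-t}\,\|u(t)\|_\infty\to\infty$, and $u\notin L^2(0,T;L^\infty)$. Axisymmetric Navier--Stokes flows without swirl are globally regular \cite{UY}, so the singularity is due to the elastic stress. We make no claim about nonsymmetric perturbations, or about the two dimensional conjecture of \cite{LLWWZ}.
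\end{remark}

Let us describe the mechanism informally. The director contains a ring of radius $R$ whose cross section is the harmonic map $Q$ at a scale $\mu\ll R$. Its line tension exerts an inward force $4\pi\lambda/R$ per unit length. A thin filament meets little viscous resistance, and the ring moves with the speed $V=\lambda L/(\nu R)$, where $L\approx\log(R/\mu)$. The difficulty is to keep the ring thin, without letting $\mu$ vanish, until $R=0$. We orient the cross section so that the gradient of the surrounding director makes $\mu$ \emph{grow}. On the other hand, the core moves faster than the fluid around it, and this erodes the slowly decaying tail of $Q$. The two effects give $L\dot\mu\approx\frac12-c\mu V^2L$, which has the attracting equilibrium $\mu\asymp R^2/L^3$. The proof is a continuity argument. The velocity and the outer part of the director are estimated by Duhamel's formula. The thickness is controlled by two integral identities, which need only energy bounds for the velocity in the core. This is why $\lambda$ need not be small.

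Several ingredients come from earlier work. Rings of this shape were used by D\'avila, del Pino, Pesce and Wei \cite{DPPW} to construct harmonic map flows that blow up on a circle of positive radius. A transported curvature motion of concentration lines was suggested in \cite{LW}. The effect of the surrounding gradient on the scale of a bubble is the basis of \cite{CDY,RS,DPW}, where it has the opposite sign. The field $W$ below goes back to Belavin and Polyakov \cite{BP}, and our functional $G$ is a corrected scale parameter in the spirit of \cite{GNT}.

Section \ref{sec2} collects auxiliary facts. Section \ref{sec3} contains the a priori estimates, and Theorem \ref{main} is proved in Section \ref{sec4}. Replacing $(t,u,\nu,\lambda)$ by $(\gamma t,u/\gamma,\nu/\gamma,\lambda/\gamma^2)$ does not affect the theorem, so from now on $\gamma=1$.

\section{Preliminaries}\label{sec2}

We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Discs in $\R^2$ are denoted by $B_a(\xi)$, and $B_a=B_a(0)$.

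\begin{lemma}[See \cite{HW,HLX}]\label{local}
Let $u_0\in H^3$ be solenoidal, $|d_0|=1$, and $d_0-e\in H^4$ for a constant vector $e$. Then \eqref{1.1}--\eqref{1.2} has a unique maximal solution with $(u,d-e)\in C([0,T);H^3\times H^4)$. It is smooth for $t>0$ and satisfies \eqref{energy}. If $T<\infty$, then $\|u\|_\infty+\|\nabla d\|_\infty$ is unbounded on $[0,T)$.
\end{lemma}

By uniqueness, symmetric data give symmetric solutions. Let $\mathcal K(x,h)$ and $\mathcal O(x,h)$ be the kernels of $e^{h\Delta}$ and $e^{\nu h\Delta}\mathbb P$, where $\mathbb P$ is the Leray projection. They obey the classical bounds $|\nabla^j\mathcal K|+|\nabla^j\mathcal O|\le C(|x|+\sqrt h)^{-3-j}$.

\begin{lemma}\label{kernel}
Let $x,x'$ have coordinates $(r,\theta,z)$, $(r',\theta',z')$, and put $\dd'=|(r-r',z-z')|+\sqrt h$. Then, for $j\ge0$,
\begin{equation}\label{ker}
\int_0^{2\pi}\frac{d\theta'}{(|x-x'|+\sqrt h)^{3+j}}\le\frac{C}{(\dd')^{2+j}(r'+\dd')},\qquad
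\int_\R\mathcal O(\sigma\et,h)\er\,d\sigma=\frac{\er}{8\pi\nu h}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|x-x'|+\sqrt h\ge\dd'$, and the set of $\theta'$ with $|x-x'|\le a$ has measure at most $C\min\{1,a/r'\}$. A dyadic sum gives the inequality. By the Fourier transform, the line integral equals $(2\pi)^{-2}\int_{\R^2}(I-\zeta\otimes\zeta/|\zeta|^2)e^{-\nu h|\zeta|^2}d\zeta\;\er$, where $\R^2$ is the plane orthogonal to $\et$.
\end{proof}

\begin{lemma}\label{log}
Let $f\in H^1(B_3)$, $|\xi|\le1$ and $0<a\le b\le2$. Let $(f)_a$ be the mean of $f$ over $B_a(\xi)$, and $\eta=|y-\xi|$. Then
\begin{gather*}
\big(|f-(f)_b|^2\big)_a+\big(|f-(f)_a|^2\big)_b\le C\log\frac{2b}a\,\|\nabla f\|_2^2,\qquad (|f|^2)_a\le C\log\frac4a\,\|f\|_{H^1}^2,\\
\int_{B_2(\xi)}\frac{a|f-(f)_a|^2}{(\eta+a)^3}\le C\|\nabla f\|_2^2,\qquad
\int_{B_2(\xi)}\frac{|f-(f)_a|^2}{(\eta+a)^2}\le C\log^2\frac4a\,\|\nabla f\|_2^2 .
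\end{gather*}
\end{lemma}

\begin{proof}
The means of $f$ over two concentric circles of radii $a<b$ differ by at most $\sqrt{\log(b/a)}\|\nabla f\|_2$. With the Poincar\'e inequality this gives the first line. The second follows by summing over dyadic annuli.
\end{proof}

For a map $n$ from a planar domain to $\mathbb S^2$, let $\Pi_n$ be the projection onto $n^\perp$, let $\nabla_i=\Pi_n\partial_i$, and put
$$
W(n)=\partial_1n-n\times\partial_2n,\qquad J(n)=n\cdot(\partial_2n\times\partial_1n),\qquad \tau_0(n)=\Pi_n\Delta n .
$$

\begin{lemma}\label{alg}
For every constant vector $e$,
\begin{gather}
|\nabla n|^2=2J+|W|^2,\qquad \tau_0=\nabla_1W+n\times\nabla_2W,\label{bog}\\
2Jn=\partial_2\big((n-e)\times\partial_1n\big)-\partial_1\big((n-e)\times\partial_2n\big).\label{jac}
\end{gather}
If $w\perp n$ has compact support, then
\begin{equation}\label{weit}
\int|\nabla_1w+n\times\nabla_2w|^2=\int\big(|\nabla_1w|^2+|\nabla_2w|^2+J|w|^2\big).
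\end{equation}
\end{lemma}

\begin{proof}
The first three identities follow by expansion, using $\nabla_1\partial_2n=\nabla_2\partial_1n$ and $Jn=\partial_2n\times\partial_1n$. For the last one, integrate the cross term by parts and use $[\nabla_1,\nabla_2]w=Jn\times w$.
\end{proof}

Let $\mathcal B$ be the family of the maps $\mathsf OQ((\cdot-\xi)/m)$ with $\mathsf O\in SO(3)$, $\xi\in\R^2$, $m>0$.

\begin{lemma}[See \cite{BMS}]\label{rigid}
If $n:\R^2\to\mathbb S^2$, $\nabla n\in L^2$ and $\int J(n)=4\pi$, then there is $P\in\mathcal B$ with $\|\nabla(n-P)\|_2^2\le C(\|\nabla n\|_2^2-8\pi)=C\|W(n)\|_2^2$. The constant $C$ is absolute.
\end{lemma}

Finally, for $U=Q(y/m)$, $Z=\partial_mU$ and $\eta=|y|$, direct computation gives $W(U)=0$ and
\begin{equation}\label{Q}
\begin{gathered}
|\nabla U|^2=\frac{8m^2}{(\eta^2+m^2)^2},\qquad |Z|=\frac{2\eta}{\eta^2+m^2},\qquad \partial_iU\cdot Z=-\frac{4my_i}{(\eta^2+m^2)^2},\\
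\big|\partial_mZ+|Z|^2U\big|\le\frac{Cm}{(\eta+m)^3},\qquad \frac1m\int U_1\partial_1U_3=-\int U_1\,\partial_1U\cdot Z=2\pi .
\end{gathered}
\end{equation}

\section{A priori estimates}\label{sec3}

In this section $(\bar u,\bar d)$ is a symmetric pair as in Lemma \ref{local}, normalized by
\begin{equation}\label{norm}
\bar d(0)=e_3,\qquad\partial_z\bar d(0)=e_2 .
\end{equation}
The horizontal derivatives of $\bar d$ vanish at the origin by symmetry.

We use constants $a_0\in(0,\frac18)$, $a_1>8$, large constants $K,A,B$, and a small radius $R_0$. They are chosen in this order. The letters $c_*,C_*$ and the symbol $O_*$ involve constants depending only on $\nu$ and $\lambda$. Constants $c,C$ and the symbol $O$ may also depend on $\bar u,\bar d,a_0,a_1,K,A$, and $C_B$ may in addition depend on $B$. By $o(1)$ we mean a quantity which tends to zero as $R_0\to0$, uniformly in time and in the data below, when all other parameters are fixed. To a small radius $R$ we associate
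$$
L=\log\frac1R,\qquad k=KL^{-3/2},\qquad \ell=kR,\qquad \kappa=kL^{1/8},\qquad V=\frac{\lambda L}{\nu R}.
$$

\paragraph{The data.}
Let $L_0,\ell_0$ correspond to $R_0$. Put $\mu_0=R_0^2L_0^{-3}$ and $\mathsf y=(r-R_0,z)$. Let $\mathsf O(x)$ be the rotation of smallest angle taking $e_3$ to $\bar d(x)$. With $Q(\infty)=e_3$, define
\begin{equation}\label{data}
d^\circ=\mathsf O(x)\,Q\Big(\frac{\mathsf y}{\mu_0\chi(|\mathsf y|/\ell_0)}\Big)\ \text{ if }|\mathsf y|<2\ell_0,\qquad d^\circ=\bar d\ \text{ otherwise}.
\end{equation}
This map is symmetric, it is as regular as $\bar d$, and
\begin{equation}\label{data2}
|\nabla^j(d^\circ-\bar d)|\le C_*\mu_0(|\mathsf y|+\mu_0)^{-1-j},\qquad j=0,1 .
\end{equation}
Moreover $|W(d^\circ)|\le C$, where $W$ is taken in the variables $(r,z)$. Let $(u,d)$ be the solution with any symmetric data satisfying $\|u_0-\bar u\|_{H^3}+\|d_0-d^\circ\|_{H^4}\le\ell_0^3$. Its energy is at most $C$.

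\paragraph{The hypotheses.}
Fix a smooth $F\ge0$ on $[-1,1]$ which vanishes on $[0,1]$ and satisfies $\int_{\R^2}F(Q_3)=1$. Define the thickness $\mu(t)$ and the radius $R(t)$ by
\begin{equation}\label{mom}
\mu^2=\iint_{|x|\le4R_0}F(d_3)\,drdz,\qquad R\mu^2=\iint_{|x|\le4R_0}rF(d_3)\,drdz .
\end{equation}
They are $C^1$ while $\mu>0$, and $|\mu(0)-\mu_0|+|R(0)-R_0|=o(\mu_0)$. From now on $L,k,\ell,\kappa,V$ correspond to $R(t)$, and primes indicate values at a time $t'\le t$. Put
$$
\varrho=|(r-R,z)|,\quad q=\min\{1,\max\{\varrho/\ell,\ell\}\},\quad \rr=\min\{|x|+R,R_0\},\quad H=\frac{|\log\rr|^{1/8}}{\rr}.
$$
The set $\{\varrho<\ell\}$ is called the \emph{tube}. We assume the following on an interval $[0,T_*]$ with $T_*<T$.
\begin{itemize}
\item[(H1)] $|\nabla d|\le Aq^{-2}$ and $|u|\le Hq^{-1/2}+\ell^{-1/2}(q^{-3/2}-1)$ in $\R^3$.
\item[(H2)] $|d-Q((r-R,z)/\mu)|\le\frac1{10}$ for $|x|\le4R_0$, and $a_0\le\mu L^3/R^2\le a_1$.
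\item[(H3)] If $t-t'\le B\ell'^2$, the integral of $\iint_{\varrho<\ell}|W(d)|^2drdz$ over $[t',t]$ is at most $B^2\ell'^4$.
\item[(H4)] If $t-t'\le\ell'^2$, then $|R-R'|\le\sqrt{t-t'}$ and $|R-R'+V'(t-t')|\le\frac14V'\ell'^2$.
\end{itemize}
Applying (H4) on consecutive intervals, we find for all $t'\le t$, with $h=t-t'$,
\begin{equation}\label{time}
\begin{gathered}
R\le(1+o(1))R',\qquad h\le C_*R'^2/L',\\
h\ge c_*R'^2/L'\ \text{ if }R'\ge2R,\qquad |R-R'|\le C_*\sqrt h\ \text{ if }h\le R^2/L^2 .
\end{gathered}
\end{equation}
A \emph{stage} is the set of times $t'$ with $2^{-j-1}<R'\le2^{-j}$. On it $L'\asymp j\ge c_*L_0$. Hence the sum of $L'^{-b}$ over all stages is $o(1)$ if $b>1$.

\paragraph{Rescaled variables.}
Given $t_0$, we freeze $R,L,k,\ell,\kappa$ at their values at $t_0$ and set
$$
y=\frac{(r-R,z)}\ell,\quad s=\frac{t-t_0}{\ell^2},\quad v=\ell(u^r,u^z),\quad \xi=\Big(\frac{R(t)-R}\ell,0\Big),\quad m=\frac{\mu(t)}\ell .
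$$
Gradients, $W$, $\tau$, stresses and the pressure are rescaled accordingly. We write
$$
\eta=|y-\xi|,\qquad\he=\eta+\ell,\qquad\omega=\ell\he^{-3},\qquad\bar m=a_1K^{-2}\ell .
$$
A \emph{window} is an interval $I\subset[-S,S]$ of values of $s$ corresponding to times in $[0,T_*]$, where $S$ is independent of $R_0$. Terms $o(1)$ may depend on $S$, but the constants $C_*,C,C_B$ do not. We write $[f]$ for the increment of $f$ over $I$. On a window, $R(t)/R=1+o(L^{-1})$, $\xi=o(1)$ and $c\ell\le m\le2\bar m$. Note also that $\log(1/\ell)=L+O(\log L)$. With $\beta=v-(k/(1+ky_1),0)$, we have for bounded $y$
\begin{equation}\label{eqd}
d_s+v\cdot\nabla d=\tau,\quad d_s+\beta\cdot\nabla d=\tau_0(d),\quad \dv((1+ky_1)v)=0,\quad|\dv\beta|\le2k|\beta| .
\end{equation}
In $B_{10}$ the hypotheses give
\begin{equation}\label{pt}
|\nabla d|\le\frac{C\ell}{\he^2},\qquad|v|\le\frac{C\kappa}{\he^{1/2}}+\frac{C\ell^{1/2}}{\he^{3/2}},\qquad\int_I\|W(d)\|_{L^2(B_{10})}^2\le C_B\ell^2(|I|+1).
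\end{equation}

\paragraph{The force.}
Let $\ee=\frac12|\nabla d|^2$ in the tube and $\ee=0$ elsewhere. Define $\Phi$ by $\nabla d\odot\nabla d=\ee(I-\et\otimes\et)+\Phi$. Then $|\Phi|\le C_*|\nabla d||W|$ in the tube, and \eqref{1.1} becomes
\begin{equation}\label{force}
u_t-\nu\Delta u+\nabla(p+\lambda\ee)=-\frac{\lambda\ee}r\er-\dv\mathbb T,\qquad\mathbb T=u\otimes u+\lambda\Phi .
\end{equation}
Outside the tube, $|\mathbb T|\le CH^2$. The same bound holds on average in the tube:
\begin{equation}\label{avg}
\int_I\int_{B_{10}}(|v|^2+|\Phi|)\,dyds\le C\kappa^2(|I|+1).
\end{equation}
For $\Phi$, and for $|v|^2$ on $\{\eta\ge\ell^{2/3}\}$, this follows from \eqref{pt}. By Lemma \ref{log}, the remaining part is at most $C\ell^{4/3}L\int_I(\|\nabla v\|_{L^2(B_3)}^2+\kappa^2)$, which is $O(\ell^{4/3}L/R)=o(\kappa^2)$ by \eqref{energy}.

We begin with the local energy estimate. Put $D=\|v\|_{H^1(B_5)}+\|\tau\|_{L^2(B_5)}+k$, and observe that $k^2L=K^2L^{-2}$.

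\begin{lemma}\label{L1}
On every window,
\begin{gather}
|\dot\xi-(v)_m|\le C_*D,\qquad|\dot\xi|\le C_*\sqrt L\,D,\qquad\int_ID^2\le C_*k^2L(|I|+1),\label{D}\\
\|v\|_{L^2(B_5)}^2+\|W(d)\|_{L^2(B_5)}^2+\Big|\int\ee\,dy-4\pi\Big|\le CL^{-2}.\label{small}
\end{gather}
\end{lemma}

\begin{proof}
For a smooth function $f(y)$,
\begin{equation}\label{mod}
\frac d{ds}\int fF(d_3)=\int\big(\dv(fv)F(d_3)+fF'(d_3)\tau_3\big).
\end{equation}
By (H2), $F(d_3)$ is supported in $B_{2m}(\xi)$. Take $f=y-\xi$, with $\xi$ frozen, and use Lemma \ref{log}. This gives the two bounds for $\dot\xi$.

For the other bounds we may assume $|I|\le1$. Extend $I$ to the left by at most one unit, so that $\int_{B_{10}}(|v|^2+|W|^2)\le C\kappa^2$ at its left endpoint. This is possible by \eqref{pt} and \eqref{avg}, unless we reach $t=0$, where the inequality holds anyway. We use the identity
\begin{align*}
&\frac d{dt}\int\frac\phi2(|u|^2+\lambda|\nabla d|^2)\,dx+\int\phi(\nu|\nabla u|^2+\lambda|\tau|^2)\,dx\\
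&\quad=\int\Big(\frac\nu2|u|^2\Delta\phi+\Big(\frac{|u|^2+\lambda|\nabla d|^2}2+p\Big)u\cdot\nabla\phi-\lambda d_t\cdot(\nabla\phi\cdot\nabla)d\Big)dx
\end{align*}
with $\phi=\chi(|y|/5)^2$. After rescaling and division by $2\pi R$, the measure is $(1+ky_1)dy$.

On the annulus $5\le|y|\le10$ we have $|v|\le C\kappa$ and $|\nabla d|\le C\ell$. By \eqref{force}, the rescaled pressure there is a sum of three terms. The part of $\mathbb T$ outside the tube gives a function of BMO norm at most $C\kappa^2$. The part inside gives a function bounded by $C\int_{B_2}|\mathbb T|dy$. The force $\lambda\ee\er/r$ gives a function with gradient at most $Ck$. Constants can be subtracted from $p$, since $\int u\cdot\nabla\phi=0$. Thus, after absorbing half of $\lambda\phi|\tau|^2$, the time integral of the right side is at most $C\kappa^2$.

By (H2), and since $d$ maps $\partial B_1(\xi)$ to a curve of length $O(\ell)$, we have $\int_{B_1(\xi)}J=4\pi+O(\ell^2)$. Hence $\int\phi J(1+ky_1)=4\pi(1+k\xi_1)+O(\ell)$ by \eqref{pt}. Let $\mathcal E=\frac12\int\phi(|v|^2+\lambda|W|^2)(1+ky_1)$. From \eqref{bog} and \eqref{avg} we obtain
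$$
\sup_I\mathcal E+c_*\int_ID^2\le C\kappa^2+C_*k\int_I|\dot\xi|\le C\kappa^2+C_*k\sqrt L\int_ID .
$$
Since $C\kappa^2\le k^2L$, Young's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{L2}
As $R_0\to0$, uniformly in time, $d(\xi+m\,\cdot)\to Q$ in $C^1_{loc}(\R^2)$ and $mv(\xi+m\,\cdot)\to0$ in $C_{loc}(\R^2)$. The first quantity in (H2) is $o(1)$, and
\begin{equation}\label{hardy}
\int_{B_2(\xi)}\omega|W(d)|^2\le CD^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{energy} and \eqref{time}, $d(t)-\bar d=o(1)$ in $L^1(\{|x|\le1\})$. Since $|\nabla d|\le A$ outside the tube, $d=e_3+o(1)$ on $\{|x|\le4R_0,\ \varrho\ge\ell\}$.

Rescale the original variables parabolically so that $\mu(t)$ becomes $1$. Then (H1) bounds $u$ and $\nabla d$ by $C$ on $\R^3$ during the preceding unit of time, or since $t=0$. Duhamel's formula, and in the second case the form of the data, bounds them in $C^{1/2}$ at time $t$. So along any sequence with $R_0\to0$ we can extract limits. The limit velocity vanishes by \eqref{small}. By \eqref{pt} and \eqref{small}, the limit $P$ of the directors satisfies $W(P)=0$, $\int J(P)=4\pi$ and $P(\infty)=e_3$. Thus $P\in\mathcal B$. Symmetry and \eqref{mom} leave only $P(y)=Q(\pm y)$, and (H2) selects the plus sign. The oscillation of $d$ on $\{M\ell\le\eta\le1\}$ is at most $C/M$, so the convergence in (H2) is uniform.

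Apply \eqref{weit} to $w=\chi(\eta/2)W$. By \eqref{bog},
$$
\|\nabla|w|\|_2^2+\frac12\int|\nabla d|^2|w|^2\le CD^2+\frac12\|w\|_4^4 .
$$
The last term is absorbed by Ladyzhenskaya's inequality and \eqref{small}. Since $|\nabla d|\ge1/m$ on $B_m(\xi)$, we get $(|w|)_m\le CD$, and Lemma \ref{log} gives \eqref{hardy}.
\end{proof}

Next we estimate the velocity and determine the speed of the ring.

\begin{lemma}\label{L3}
(a) The bound for $u$ in (H1) holds with an additional factor $\frac12$.

(b) $|u|\le CL^{-3/4}R^{-1}$ for $|x|\le R/6$.

(c) If $t\ge\ell^2$, then $|u|\ge V/5$ on $\{\varrho=\ell^{5/4}\}$.

(d) On a window with $|I|\le1$, we have $[\xi_1]=-\frac\lambda\nu kL\big(|I|+O(L^{-1/3})\big)$.
\end{lemma}

\begin{proof}
We apply Duhamel's formula to \eqref{force} at a point $(x,t)$. The initial velocity contributes $O(1)$. Put $h=t-t'$ and $\dd=\varrho(x,t')+\sqrt h$. The sources lying in the tube at time $t'$ are called \emph{near} if $\varrho(x,t)\le4\ell$ and $h\le\ell^2$. All other sources are called \emph{remote}.

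\emph{Step 1. Remote sources.} By \eqref{time}, remote sources in the tube have parabolic distance at least $c\ell'$ from $(x,t)$. So, for fixed $\theta'$, the kernel bound varies by a bounded factor over a cross section of the tube and a time interval of length $\ell'^2$. By \eqref{avg}, we may therefore replace $|\mathbb T|$ by $CH^2$ for all remote sources. (An incomplete time interval at $t'=0$ is completed by freezing $H$.) Since $H(x',t')\le CH(x,t')\max\{1,|x|/|x'|\}^{5/4}$, we have
\begin{equation}\label{conv}
\int_{\R^3}\frac{H(x',t')^j\,dx'}{(|x-x'|+\sqrt h)^4}\le\frac{CH(x,t')^j}{\sqrt h},\qquad j=1,2 .
\end{equation}
Let $\rr=\rr(x,t)$. By \eqref{time}, a stage with $R'\ge\rr$ contributes at most $CL'^{-1/4}/R'$, and all times with $R'\le\rr$ together contribute at most $C|\log\rr|^{-1/4}/\rr$. The remote stress thus gives at most $C|\log\rr|^{-1/4}/\rr$.

By \eqref{ker}, the remote part of the force $\lambda\ee\er/r$ gives at most $C\int\dd^{-2}(|x|+R')^{-1}dt'$. At times with $|x|/2\le R'\le2|x|$, we use $\dd^2\ge c(\ell'^2+h)$ and $h\le C_*R'^2/L'$, and get $C\rr^{-1}\log|\log\rr|$. At the other times $\dd\ge c(|x|+R')$, and we get $C(\rr|\log\rr|)^{-1}$. Altogether, the remote sources contribute
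\begin{equation}\label{remote}
O(\rr^{-1}\log|\log\rr|)=o(H).
\end{equation}

If $|x|\le R/3$, there are no near sources and no times with $R'\le2|x|$, so $|u|\le CL^{-1/4}/R$. Now let $|x|\le R/6$ and estimate the stress again. On $|x'|\le R'/3$ we have just shown that $|\mathbb T|\le CL'^{-1/2}R'^{-2}$, which gives $CL'^{-1}/R'$ per stage. On $|x'|\ge R'/3$ the kernel is at most $C|x'|^{-4}$, which gives $CL'^{1/4}R'^{-3}\cdot R'^2/L'$ per stage. This proves (b).

\emph{Step 2. Near sources.} Rescale at $t_0=t$, so that $\eta=|y|\le4$ and $0\le h\le h_0:=\min\{1,t/\ell^2\}$. By \eqref{D}, $|\xi(-h)|\le CL^{-1/2}\sqrt h$. Hence recentering the sources at $\xi(-h)$ changes the kernel bounds only by a constant factor. The force contributes
$$
v^{(1)}=-\lambda\int_0^{h_0}\!\!\int\ee(y',-h)\int_0^{2\pi}\mathcal O(x-x',h)\er(x')\,d\theta'\,dy'\,dh ,
$$
where $x,x'$ are now rescaled as well. By \eqref{ker} and \eqref{pt}, the range $h\le\he^2$ gives at most
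$$
Ck\int\log\Big(1+\frac{\he^2}{|y-y'|^2}\Big)\frac{\ell^2\,dy'}{(|y'|+\ell)^4}\le Ck .
$$
For $h\ge\he^2$ put $\theta'-\theta=k\sigma$ with $|\sigma|\le\pi/k$. Then $x'-x=\sigma\et+O(|y-y'|+k|\sigma|+k\sigma^2)$ and $\er(x')=\er+O(k|\sigma|)$. By \eqref{ker}, the inner integral equals
$$
\frac{k\,\er}{8\pi\nu h}+O\big(k|y-y'|h^{-3/2}+k^2h^{-1}\big).
$$
Using \eqref{small} and $\int|y-y'|\ee\,dy'\le C(\he+L^{-1/2}\sqrt h)$, we conclude that
\begin{equation}\label{v1}
v^{(1)}=-\frac\lambda\nu k\Big(\er\log^+\frac{\sqrt{h_0}}{\he}+O\big(1+L^{-1/2}|\log\he|\big)\Big).
\end{equation}

The stress contributes a term $v^{(2)}$ with $|v^{(2)}|\le C\iint|\mathbb T|(|y-y'|+\sqrt h)^{-3}dy'dh$. Let $\eta\ge\ell$ and $\eta_1=\frac14\ell^{1/3}\eta^{2/3}$. Outside $B_{\eta_1}(\xi)$ we use $|\mathbb T|\le C\kappa^2\he'^{-1}+C\ell\he'^{-3}$, where $\he'$ refers to $y'$, and integrate in $h$ first. This gives $C\kappa^2(1+|\log\eta|)+C\ell/(\eta\eta_1)$. On $B_{\eta_1}(\xi)$ the kernel is at most $C(\eta+\sqrt h)^{-3}$, and $\int|\mathbb T|\le C\eta_1^2LD^2+C\|W\|_2$. This gives $C\eta_1^2\eta^{-3}+C_B\ell\eta^{-2}$. Therefore
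\begin{equation}\label{v2}
|v^{(2)}|\le C\kappa^2(1+|\log\eta|)+C_B\ell^{2/3}\eta^{-5/3},\qquad\ell\le\eta\le4 .
\end{equation}

\emph{Step 3. Conclusion.} If $M$ is large, depending on $B$, then \eqref{remote}--\eqref{v2} give (a) for $\eta\ge M\ell$. Lemma \ref{L2} gives it for $\eta\le M\ell$. Taking $\eta=\ell^{1/4}$ in the same estimates gives (c).

For (d), let $b=\ell L^2$. By \eqref{D} and Lemma \ref{log}, $\int_I|\dot\xi-(v)_b|\le Ck\sqrt{L\log L}$. On $B_b(\xi)$, the remote sources give $O(k\log L)$. Also $v^{(1)}=-\frac\lambda\nu k(L\er+O(\sqrt L))$ there, except during the first $1/L$ units of time after $t=0$, when $v^{(1)}=O(kL)$. Finally, H\"older's inequality and $H^1\subset L^8$ show that
$$
(|v^{(2)}|)_b(s)\le C\int_0^{h_0}\Big(h^{-3/4}D(s-h)^2+\min\{h^{-3/2},b^{-2}h^{-1/2}\}\|W(s-h)\|_{L^2(B_2)}\Big)dh .
$$
The integral of this over $I$ is at most $Ck^2L+C_B\ell/b\le C_BL^{-2}$. This proves (d).
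\end{proof}

Away from the core, the director is close to $\bar d$.

\begin{lemma}\label{L4}
In the original variables, for $\varrho\ge\ell^2$,
\begin{equation}\label{outer}
|\nabla d-e^{t\Delta}\nabla\bar d|\le\frac{\ell^2}{\varrho^2}\Big(\frac{C_*a_1}{K^2}+C_B\Big(\frac{\ell^2}\varrho\Big)^{1/2}\Big)+o(1).
\end{equation}
If $A$ is large, depending only on $\nu,\lambda,\bar d,a_0,a_1,K$, then $|\nabla d|\le\frac12Aq^{-2}$. Moreover, for every window there is a unit vector $e=e_3+o(1)$, orthogonal to $e_2$, such that
\begin{equation}\label{ann}
|d-e-\ell y_2e_2|+|\nabla_y(d-\ell y_2e_2)|\le C_*\bar m\qquad\text{for }\tfrac12\le|y|\le5,\ s\in I .
\end{equation}
\end{lemma}

\begin{proof}
We apply Duhamel's formula to $d_t-\Delta d=\mathcal S:=|\nabla d|^2d-u\cdot\nabla d$, with $h$, $\dd$ and $\rr$ as above. We split $\mathcal S$ by the cutoff $\chi(\varrho/\ell)$.

\emph{Step 1. The outer source.} It is supported outside the tube and bounded by $A^2+A|u|$. The term $A^2$ contributes $O(\sqrt t)$ to $\nabla d$. For the other term, \eqref{conv} and \eqref{time} show that the times with $R'\le12\rr$ contribute at most $C|\log\rr|^{-3/8}$. At the other times $|x|\le R'/12$. Then Lemma \ref{L3}(b) and the Gaussian decay of $\mathcal K$ bound the spatial integral by $Ch^{-1/2}R'^{-1}(L'^{-3/4}+L'^{1/8}e^{-cL'})$. This is $CL'^{-5/4}$ per stage. So the outer source contributes $o(1)$.

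\emph{Step 2. Moments of the inner source.} Rescale at the time considered and put $\Sigma=\chi(\eta)(1+ky_1)\mathcal S$. We claim that
\begin{equation}\label{Sig}
|\Sigma|\le\frac{C\ell^{3/2}}{\he^{7/2}}+\frac{C\kappa\ell}{\he^{5/2}},\qquad\int\eta|\Sigma|\le C_*m,\qquad \mathcal M:=\Big|\int\Sigma\Big|\le C\|W\|_{L^2(B_2)}^2+C\kappa\ell .
\end{equation}
The first bound follows from \eqref{pt}. The second follows from the first and Lemma \ref{L2} by dominated convergence. For the third, let $e'$ be a value of $d$ on $\{\eta=1\}$, so that $|d-e'|\le C\ell/\he$. Write $\mathcal S=|W|^2d+2Jd-v\cdot\nabla(d-e')$, and integrate by parts using \eqref{jac} and \eqref{eqd}.

\emph{Step 3. The inner source.} In the original variables its contribution at time $t'$ is $\iint\mathsf k\,\Sigma\,dr'dz'$, where $\mathsf k=R'\int_0^{2\pi}\nabla\mathcal K(x-x',h)d\theta'$. By \eqref{ker}, $|\nabla^j\mathsf k|\le C_*(\dd')^{-3-j}$. Hence
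$$
|\mathsf k(r',z')-\mathsf k(R',0)|\le C_*\varrho(x',t')\,\dd^{-4}+C_*(\dd')^{-3}\mathbf 1_{\{\dd'<\dd/4\}} .
$$
If $\dd'<\dd/4$ at a point of the support of $\Sigma$, then $h\le\ell'^2$, and $\dd\asymp\varrho(x',t')\asymp\varrho(x,t)$ by (H4). By the first bound in \eqref{Sig}, the last term therefore contributes in total at most $C\ell^2\varrho^{-2}((\ell^2/\varrho)^{1/2}+\kappa)$. What remains is at most
\begin{equation}\label{dip}
C_*\int_0^t\big(\mu'\dd^{-4}+\mathcal M(t')\dd^{-3}\big)dt'+C_*\mu_0\,\dd^{-2}\big|_{t'=0}+o(1).
\end{equation}
Here we have included $\nabla e^{t\Delta}(d_0-\bar d)$, which is estimated from \eqref{data2} by cutting off at $|\mathsf y|\sim\dd/4$.

For $h\le R^2/L^2$ we have $\dd\ge c_*(\varrho+\sqrt h)$ by \eqref{time}. By (H2), (H3) and \eqref{Sig}, this part of \eqref{dip} is at most
$$
C_*a_1K^{-2}\ell^2\varrho^{-2}+C\kappa\ell\varrho^{-1}+C_B(\ell^4\varrho^{-3}+\ell^2\varrho^{-1}).
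$$
For $h\ge R^2/L^2$ we use $\dd\ge\sqrt h$. The times with $R'\le2R$ give $O(L^{-1})$, and each earlier stage gives $O(L'^{-2})$. This proves \eqref{outer}.

If $M$ is large, then \eqref{outer} gives $|\nabla d|\le(\|\nabla\bar d\|_\infty+C_*a_1+1)q^{-2}$ for $\varrho\ge M\ell^2$. For $\varrho\le M\ell^2$, Lemma \ref{L2} gives $|\nabla d|\le C_*(a_1+K^2/a_0)q^{-2}$. This determines $A$.

\emph{Step 4. Proof of \eqref{ann}.} Let $f=d-\ell y_2e_2$ and fix $M\ge5$. By \eqref{outer} and \eqref{norm}, $|\nabla f|\le C_*\bar m|y|^{-2}+o(\ell)$ for $\frac12\le|y|\le2M$. Let $f_M(s)$ be the mean of $f$ with weight $\chi(|y|/M)(1+ky_1)$. On this annulus, $|f-f_M|\le C_*\bar m+C\ell M^{-2}$. The equation and \eqref{Sig} give $|\dot f_M|\le C\ell M^{-3}+C\|W\|_{L^2(B_3)}^2+o(\ell)$. Choose $M$ large, depending on $S$. Then $f_M$ varies by at most $\bar m$ on $I$. We take for $e$ the value of $d$ at $y=(1,0)$ at one time in $I$.
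\end{proof}

It remains to control the thickness. Fix a window. Rotate the target about $e_2$ so that $e$ becomes $e_3$, and write $d=\mathsf R_{\ell y_2}n$. Here $\mathsf R_\vartheta$ is the rotation about $e_1$ taking $e_3$ to $e_3\cos\vartheta+e_2\sin\vartheta$. The map $n$ has the same parity as $d$. Since the generator of $\mathsf R_\vartheta$ is $a\mapsto a\times e_1$, \eqref{eqd} gives
\begin{equation}\label{eqn}
n_s+\beta\cdot\nabla n=\tau_0(n)+2\ell n_1\,\partial_2n\times n+g,\qquad g\perp n,\quad|g|\le C_*\ell(|\beta|+\ell).
\end{equation}
By \eqref{pt} and \eqref{ann},
\begin{equation}\label{npt}
\he|n-e_3|+\he^2|\nabla n|\le C\ell\ \text{ in }B_5,\qquad|n-e_3|+|\nabla n|\le C_*\bar m\ \text{ in }B_5\setminus B_{1/2}.
\end{equation}
Also $|W(n)|=|W(d)|+O_*(\ell)$, so \eqref{small}, \eqref{hardy} and the convergence in Lemma \ref{L2} hold for $n$. In the window we now redefine $m,\xi$ by $m^2=\int F(n_3)$ and $m^2\xi=\int yF(n_3)$. This changes them by $o(\ell)$. The right side of \eqref{eqn} has $L^2$ norm at most $C_*D$, so the argument following \eqref{mod} gives
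\begin{equation}\label{mod2}
|\dot m|+|\dot\xi-(\beta)_m|\le C_*D .
\end{equation}
From here on $W=W(n)$, and
$$
U=Q\Big(\frac{y-\xi}m\Big),\qquad Z=\partial_mU,\qquad\varphi=n-U,\qquad\delta^2=\|W\|_{L^2(B_1)}^2+\bar m^2 .
$$

\begin{lemma}\label{L5}
At each time there is $\psi$ with $\|\nabla\psi\|_{L^2(B_3)}\le C_*\delta$ such that
$$
|\nabla\varphi|\le|\nabla\psi|+C\sqrt L\,\delta\,\ell\he^{-2},\qquad\int_{B_2(\xi)}\omega|\varphi|^2\le CL\delta^2,\qquad\|\varphi\|_{L^2(B_3)}\le C\delta .
$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{rigid} to the normalization of $e_3+\chi(|y|)(n-e_3)$. By \eqref{npt}, we get $P\in\mathcal B$ such that $\psi=n-P$ satisfies the stated bound. By Lemma \ref{L2}, $P(\xi+m\,\cdot)$ is $o(1)$-close to $Q$ in $\mathcal B$. We have $\psi\cdot(n+P)=0$, where $n+P=2U+o(1)$ on $B_{2m}(\xi)$, and the components of $U$ are linearly independent. Hence the Poincar\'e inequality gives $(|\psi|^2)_{2m}\le C\delta^2$. By Lemma \ref{log}, $\int\omega|\psi|^2\le C\delta^2$ and $|(\psi)_2|\le C\sqrt L\delta$. With \eqref{npt}, the latter gives $|P(\infty)-e_3|\le C\sqrt L\delta$.

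In the variable $(y-\xi)/m$, again called $y$, the six quantities
$$
P_1(\infty),\quad P_2(\infty),\quad\int F(P_3)-1,\quad\int yF(P_3),\quad\int_{B_1}y_1P_2
$$
are local coordinates on $\mathcal B$ centered at $Q$. Indeed, they detect successively the two tilts, the dilation, the two translations and the rotation about $e_3$. The last four vanish for $n$, by the definition of $m,\xi$ and by parity. So they are $O(\delta)$ for $P$. Thus the parameters of $P$ and $U$ differ by $O(\sqrt L\delta)$ in this variable, which proves the first two inequalities. Moreover $P-U$ is a constant plus $O(\sqrt L\delta\,\ell/\he)$. So $\varphi$ is within $C\delta$ of a constant in $L^2(B_3)$, and this constant is $O(\delta)$ by \eqref{npt}.
\end{proof}

The thickness is measured by the two functionals
$$
X=\int\chi(|y|)|n-e_3|^2,\qquad G=\int\chi(\eta)\,n\cdot Z+\Gamma(m),
$$
where $\Gamma(0)=0$ and $\Gamma'(m)=\int\chi(\eta)|Z|^2$.

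\begin{lemma}\label{L6}
For every subinterval $I$ of the window,
\begin{align}
[X]&=-2\int_I\delta^2+8\pi\ell\int_Im+O_*\big(\bar m^2(|I|+1)\big),\label{X}\\
[G]&=4\pi\ell|I|+O_*\big(K\sqrt{|I|+1}\,\|\delta\|_{L^2(I)}\big)+o(\ell).\label{G}
\end{align}
\end{lemma}

\begin{proof}
We use repeatedly that $\int_I(D+LD^2)=o(1)$, and that by Lemma \ref{log}
\begin{equation}\label{div}
\int_{B_3}|\dv\beta|\,\he^{-2}\le CkL^{3/2}D\le CD .
\end{equation}
Since $|n-e_3|^2=2(1-n_3)$, equations \eqref{eqn} and \eqref{bog} give
\begin{align*}
\dot X={}&2\int(1-n_3)\big(\Delta\chi+\dv(\chi\beta)\big)-4\int\chi Jn_3-2\int\chi|W|^2n_3\\
&-4\ell\int\chi n_1(\partial_2n\times n)_3-2\int\chi g_3 .
\end{align*}
By \eqref{jac}, \eqref{npt} and \eqref{div}, the first two terms are $O_*(\bar m^2)+O(\ell^2D)$. The last one is $O(\ell^2D)$, because $|g_3|\le|g||n-e_3|$. Splitting at $\he=\ell L$ and using \eqref{hardy}, we have
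$$
\int\chi|W|^2(1-n_3)\le C\ell^2LD^2+CL^{-2}\delta^2 ,
$$
whose time integral is $o(\ell^2)$. Finally $\partial_2U\times U=-\partial_1U$, so the fourth term is $8\pi\ell m+o(\ell^2)$ by Lemma \ref{L2}, dominated convergence and \eqref{Q}. This proves \eqref{X}.

For $G$ we differentiate in the frame moving with $\xi$. Put $\tilde\beta=\beta-\dot\xi$ and $\chi=\chi(\eta)$. Since $U\cdot\partial_mZ=-|Z|^2$,
$$
\dot G=\int\chi\big(\tau_0(n)+2\ell n_1\partial_2n\times n+g-\tilde\beta\cdot\nabla U-\tilde\beta\cdot\nabla\varphi\big)\cdot Z+\dot m\int\chi\,\varphi\cdot\partial_mZ .
$$
As before, the second term gives $4\pi\ell+o(\ell)$ and the third gives $O(\ell D)$. By \eqref{Q}, $\chi\nabla U\cdot Z$ is the gradient of a radial function supported in $\overline{B_2(\xi)}$ and bounded by $C\ell\he^{-2}$. So the fourth term is $O(\ell D)$ by \eqref{div}. Lemma \ref{log} and \eqref{mod2} give $\|\chi|\tilde\beta||Z|\|_2\le C_*LD$ and $\int\chi\omega|\tilde\beta|\le CD$. By Lemma \ref{L5}, the fifth term is at most $C_*LD\delta+C\sqrt LD\delta$. Since $\varphi\cdot U=-\frac12|\varphi|^2$ and $|\varphi|\le C\ell/\he$, \eqref{Q} shows that $|\varphi\cdot\partial_mZ|\le C\omega|\varphi|$. So the last term is $O(\sqrt LD\delta)$.

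It remains to treat the first term. By \eqref{bog} and \eqref{npt}, it equals $O_*(\bar m)-\int\chi W\cdot E$, where $E=\nabla_1\Pi_nZ-n\times\nabla_2\Pi_nZ$. Differentiating $W(U)=0$ in $m$, we find
$$
E=\Pi_n(Z\times\partial_2U-\varphi\times\partial_2Z)-(Z\cdot\varphi)W .
$$
Now $|\Pi_n(a\times b)|\le|a\cdot n||b|+|a||b\cdot n|$. We use this together with $Z\cdot U=\partial_2U\cdot U=0$, $\varphi\cdot n=\frac12|\varphi|^2$ and \eqref{npt}, and get
$$
|E|\le C|\varphi|\big(|Z||\nabla U|+|\varphi||\nabla Z|+|Z||W|\big)\le C\omega|\varphi| .
$$
By \eqref{hardy} and Lemma \ref{L5}, $\int\chi W\cdot E=O(\sqrt LD\delta)$. Hence
$$
\dot G=4\pi\ell+O_*\big((1+LD)\delta\big)+O(\ell D)+o(\ell),
$$
and \eqref{G} follows from $\int_IL^2D^2\le C_*K^2(|I|+1)$.
\end{proof}

The terms $8\pi\ell\int m$ and $4\pi\ell|I|$ describe the thickening of the ring. They cancel in a suitable combination of $X$ and $G$, and this yields an upper bound for $\delta$.

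\begin{lemma}\label{L7}
If $B$ is large, then (H3) holds with $B^2/2$ in place of $B^2$. On every window, $m$ varies by $o(\ell)$, $X=8\pi m^2L(1+o(1))$, and
\begin{equation}\label{upper}
\int_I\delta^2\le C_B\ell^2+C_*(\bar m^2+K^2m^2)|I| .
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_*=2\eta^{-2}(y-\xi,0)$ for $\ell\le\eta\le1$, and $Z_*=0$ elsewhere. Then $\|Z_*\|_2^2=8\pi\log(1/\ell)$. For $\eta\le1$ we have $|U-e_3-mZ_*|+\ell|Z-Z_*|\le C\ell^2\he^{-2}$. Also $n\cdot Z=\varphi\cdot Z$ and $\Gamma(m)=8\pi m\log(1/\ell)+O(\ell)$. By \eqref{npt} it follows that $G=\int(n-e_3)\cdot Z_*+O(\ell)$. Given $s_1$, put $m_1=m(s_1)$ and
\begin{equation}\label{Y}
Y:=X-2m_1G+m_1^2\|Z_*\|_2^2=\|n-e_3-m_1Z_*\|_{L^2(B_2)}^2+O(\ell^2).
\end{equation}
By Lemma \ref{L5}, $Y(s_1)\le C\delta(s_1)^2$. Lemma \ref{L6} and Young's inequality give, for $s\ge s_1$,
\begin{equation}\label{Yineq}
Y(s)+\int_{s_1}^s\delta^2\le C\delta(s_1)^2+C_*(\bar m^2+K^2m_1^2)(s-s_1+1)+8\pi\ell\int_{s_1}^s|m-m_1| .
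\end{equation}
In what follows we enlarge the given window to the left, before defining $n$, in order to choose $s_1$. If $t=0$ is reached, we take $s_1$ there, and then $\delta(s_1)\le C\ell$.

Consider first a window $[0,s]$ with $s\le B$. By (H3) we can choose $s_1\in[-B/2,0]$ with $\delta(s_1)^2\le CB\ell^2$. Since $Y\ge-C\ell^2$, \eqref{Yineq} gives $\int_0^s\delta^2\le CB\ell^2$. As $C$ does not depend on $B$, this improves (H3) for large $B$.

For a general window, choose $s_1$ at most one unit before it, with $\delta(s_1)\le C_B\ell$. Then $Y\le C_B\ell^2(|I|+1)$ throughout. Restrict the norm in \eqref{Y} to $\ell\le\eta\le M\ell$ and use Lemma \ref{L2}. For each fixed $M$ we get
$$
(m-m_1)^2\log M\le C_B\ell^2(|I|+1)+o(\ell^2).
$$
Hence $m-m_1=o(\ell)$. The formula for $X$ now follows from \eqref{Y}, and \eqref{upper} follows from \eqref{Yineq}.
\end{proof}

The motion of the ring forces a matching lower bound.

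\begin{lemma}\label{L8}
On every window with $|I|\ge1$, we have $\int_I\delta^2\ge c_*K^2m^2|I|$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the polar angle about $\xi$, let $0<\epsilon<\frac14$, and set $\Xi=\chi(2\eta)(1-\chi(\eta/\ell^\epsilon))\sin2\alpha$. Since $U_2$ is a radial function times $\sin\alpha$, we have $\int\nabla U_2\cdot\nabla\Xi=0$. By \eqref{eqn} and \eqref{npt},
$$
\frac d{ds}\int n_2\Xi=\int(\dot\xi-\beta)\cdot\nabla(U_2+\varphi_2)\,\Xi-\int\nabla\varphi_2\cdot\nabla\Xi+O(\ell(1+D)),
$$
while $\int n_2\Xi=O(\ell)$. On the support of $\Xi$, Lemma \ref{L5} gives $\|\nabla\varphi\|_2\le C_*\delta$. So the terms containing $\varphi$ are at most $C_*\sqrt L\,\delta+C\sqrt LD\delta$. On the same set, $\partial_1U_2=-2m\eta^{-2}(1+o(1))\sin2\alpha$. Using Lemma \ref{log} on each dyadic annulus for the second bound, we get
$$
\int\partial_1U_2\,\Xi=-2\pi\epsilon Lm(1+o(1)),\qquad\int|\beta||\nabla U_2||\Xi|\le C_*m(\epsilon L)^{3/2}D .
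$$
Integrate over $I$. By Lemma \ref{L7}, $m$ is constant up to a factor $1+o(1)$. By \eqref{D} and \eqref{mod2}, $\int_I(|\dot\xi|+\sqrt LD)\le C_*kL|I|$. By Lemma \ref{L3}(d), $[\xi_1]=-\frac\lambda\nu kL|I|(1+o(1))$. Dividing by $\sqrt L$ and recalling that $kL^{3/2}=K$, we obtain
$$
\Big(2\pi\frac\lambda\nu\epsilon-C_*\epsilon^{3/2}\Big)Km|I|\le C_*\int_I\delta+o(\ell).
$$
Choose $\epsilon$ small, depending on $\nu$ and $\lambda$, and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{prop}
The constants $a_0,a_1,K,A,B$ can be chosen so that, for all sufficiently small $R_0$, the hypotheses (H1)--(H4) hold on the whole interval $[0,T)$.
\end{proposition}

\begin{proof}
The hypotheses hold for a short time by the choice of the data, and they are closed conditions. So it suffices to improve each of them on $[0,T_*]$ by a fixed factor. Lemmas \ref{L3} and \ref{L4} do this for (H1), Lemma \ref{L2} for the first part of (H2), and Lemma \ref{L7} for (H3). For (H4), use Lemma \ref{L3}(d) and the bound $|[\xi]|\le CL^{-1/2}|I|^{1/2}$ for $|I|\le1$, which follows from \eqref{D}. It remains to improve the bounds for $a(t)=\mu L^3/R^2$.

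We use a version of $X$ which does not depend on a window:
$$
\mathsf a(t)^2=\frac{L^5}{8\pi R^4}\iint_{\varrho<\ell}\big|d(r,z,t)-d(R+\ell,0,t)\big|^2drdz .
$$
On a window, \eqref{npt} and $R(t)/R=1+o(L^{-1})$ give
$$
\mathsf a^2=\frac{K^4}{8\pi L\ell^2}\big(X+O(\ell^2)\big).
$$
By Lemma \ref{L7}, $\mathsf a=a+o(1)$, and $a=K^2m/\ell+o(1)$ varies by $o(1)$ on the window. Let the window have length $S\ge1$. Then \eqref{X}, \eqref{upper} and Lemma \ref{L8} show that
$$
8\pi a-C_*a^2-\sigma\le\frac{8\pi L}{K^2S}[\mathsf a^2]\le8\pi a-c_*a^2+\sigma,\qquad\sigma=\frac{C_*a_1^2}{K^2}+\frac{C_B}S .
$$
The constants $c_*,C_*$ depend only on $\nu$ and $\lambda$. Choose $a_0$ and $a_1$ so that $8\pi a-C_*a^2\ge a$ for $0<a\le5a_0$, and $8\pi a-c_*a^2\le-a$ for $a\ge a_1/5$. Next choose $K$ with $C_*a_1^2K^{-2}\le a_0/4$. Then choose $A$ and $B$ as in Lemmas \ref{L4} and \ref{L7}, and finally $S$ with $C_B/S\le a_0/4$.

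Divide $[0,T_*]$ into consecutive windows of length $S$, the last one possibly shorter. Over a complete window, $\mathsf a$ increases if it starts below $4a_0$, and it decreases if it starts above $a_1/4$. On each window it varies by $o(1)$, and $\mathsf a(0)=1+o(1)$. By induction, $2a_0\le a\le a_1/2$ on $[0,T_*]$.
\end{proof}

\section{Proof of the main theorem}\label{sec4}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. Choice of the data.} By symmetry, $\bar d(0)\perp e_2$, and $\partial_z\bar d(0)$ is a multiple of $e_2$. If this multiple is zero, add a small multiple of $z\chi(2|x|/\varepsilon)e_2$ to $\bar d$ and normalize the length. After an orthogonal transformation of the target preserving the line $\R e_2$, and a scaling $(u,d)\mapsto(bu,d)(bx,b^2t)$, we may assume \eqref{norm}. These transformations preserve the system, the symmetry and the properties (i)--(iii).

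Define $d^\circ$ by \eqref{data}. It equals $\bar d$ for $|x|\ge2R_0$, and $\|d^\circ-\bar d\|_{H^1}^2\le CR_0$ by \eqref{data2}. For small $R_0$, Proposition \ref{prop} applies to all symmetric data within distance $\ell_0^3$ of $(\bar u,d^\circ)$.

\emph{Step 2. Collapse of the ring.} By \eqref{time}, $T\le C_*R_0^2/L_0$. So all the requirements involving $\varepsilon$ hold when $R_0$ is small. If $R$ were bounded away from zero, (H1) would contradict Lemma \ref{local}. The first inequality in \eqref{time} therefore gives $R(t)\to0$ as $t\to T$. Thus the tube shrinks to the origin, and (ii) follows from (H1).

By Lemma \ref{L3}(d), over a time step of length $\ell^2$ the quantity $R^2/L$ decreases by $2\frac\lambda\nu\ell^2(1+O(L^{-1/3}))$. Summing over the steps from $t$ to $T$, we get
$$
\frac{R^2}L=\Big(\frac{2\lambda}\nu+o(1)\Big)(T-t)\qquad\text{as }t\to T .
$$
Hence $L=(\frac12+o(1))|\log(T-t)|$. Together with (H2), this proves (iii).

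\emph{Step 3. Blow-up of the velocity.} By Step 2, as $t\to T$,
$$
V=\frac{\lambda L}{\nu R}=\Big(\frac12\sqrt{\frac\lambda\nu}+o(1)\Big)\sqrt{\frac{|\log(T-t)|}{T-t}} .
$$
For $t$ near $T$, Lemma \ref{L3}(c) gives $|u|\ge V/5$ on $\{\varrho=\ell^{5/4}\}$. This is the first bound in (i). On $\{\varrho=\ell\}$ we have $|u|\le H\le V/10$. Integrating along the rays of the annulus between these two circles, we find
$$
\|\nabla u\|_2^2\ge\pi R\cdot\frac{2\pi(V/10)^2}{\frac14\log(1/\ell)}\ge c\,\frac{RV^2}L=c\,\frac\lambda\nu V .
$$
This is the second bound in (i).
\end{proof}

\end{document}
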